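\documentclass[12pt,leqno,oneside]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{case}{Case}
\newtheorem{subcase}{Subcase}
\numberwithin{subcase}{case}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\tX{\widetilde X}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title{Character Varieties, Volume and Extremal Finite Dehn Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a one-cusped hyperbolic $3$-manifold. Boyer and Zhang proved
that at most five Dehn fillings of $M$ have finite fundamental group, and
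that the distance between two of the corresponding slopes is at most three.
We determine when equality holds. If either bound is attained, then $M$ is
the figure-eight sister $m003$ or the census manifold $m011$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $M$ always stands for the compact core of an orientable
hyperbolic $3$-manifold which has finite volume and exactly one cusp. We
call a slope $\alpha$ on $\partial M$ {\it finite} if the Dehn filling
$M(\alpha)$ has finite fundamental group, and we write
$\Delta(\alpha,\beta)$ for the distance between two slopes.

Gordon's finite filling conjecture (see [Go]) asserts that $M$ has at most
five finite slopes, and that the distance between any two of them is at
most three. It was proved by Boyer and Zhang [BZ3]. Their theorem does not
identify the manifolds for which the bounds are attained, and to our
knowledge it was not known that there are only finitely many. We find them
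all. Manifolds are named as in the SnapPea census, so that $m004$ is the
exterior of the figure-eight knot and $m003$ is its sister.

\begin{thm}\label{three}
If $M$ has finite slopes $\alpha$ and $\beta$ with
$\Delta(\alpha,\beta)=3$, then $M$ is homeomorphic to $m003$ or $m011$.
\end{thm}

Both bounds of [BZ3] therefore drop by one for every other manifold.

\begin{cor}\label{five}
If $M$ is neither $m003$ nor $m011$, then $M$ has at most four finite
slopes, and the distance between any two of them is at most $2$.
\end{cor}

Neither manifold can be omitted, since each has five finite slopes. For
$m003$ this is an example of Weeks [We], and for $m011$ we refer to
Dunfield's census of exceptional fillings [Dn2]. We quote these two facts
only to show sharpness, and make no use of them.

The closest earlier result is due to Ni and Zhang [NiZ], who proved that two
finite slopes on the exterior of a hyperbolic knot in $S^3$ have distance at
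most $2$. Their argument relies on Heegaard Floer correction terms, and is
specific to knots in $S^3$. Since neither $m003$ nor $m011$ is such an
exterior [CDW], Corollary \ref{five} contains their bound. The census [Dn2]
covers the manifolds made of at most nine ideal tetrahedra. The analogous
extremal problem for the total number of exceptional slopes is solved in
[GHMTY].

Our starting point is the method of Boyer, Culler, Shalen and Zhang [BCSZ,
\S\S6--8], which develops that of [CGLS], [BZ1] and [BZ2]. On a curve of
$PSL_2(\C)$-characters, the trace function of a finite slope has excess
zeros only at characters of finite subgroups of $PSL_2(\C)$. These can be
listed, and their number is compared with the orders of the poles at ideal
points. In [BCSZ] the curve is known in advance, because it comes from a
free product of cyclic groups, and the comparison bounds a distance. We
argue in the opposite direction. The distance is known, and the comparison
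determines the curve. More precisely, we show that two ratios of trace
functions on the canonical curve have degree at most $4$, and we find the
relation between them. That relation determines the volume of $M$, and the
classification of cusped manifolds of small volume ([CM], [GMM], [Mi])
finishes the proof.

Several ingredients have antecedents. Ratios of trace functions are used in
[CGLS, \S1.1] and [Dn1], and [BZ3] eliminates cases by reconstructing the
$A$-polynomial. The evaluation of volumes by dilogarithms on a plane curve
follows Boyd and Rodriguez-Villegas [BR]. The identity (\ref{dilog}) below
is of the kind that underlies the formula of Cassaigne and Maillot [Ma].

Section \ref{notation} fixes notation, and Section \ref{background} collects
what we need about character varieties. In Section \ref{ratios} we introduce
the two ratios and estimate their degrees. In Section \ref{reductions} we
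reduce Theorem \ref{three} and Corollary \ref{five} to two propositions,
which are proved in Sections \ref{proofone} and \ref{prooftwo}.

\section{Notation and Definitions}\label{notation}

We use one symbol for a primitive class in $H_1(\partial M)$, for the slope
it determines, and for a corresponding element of $\pi_1(M)$.

\begin{defn}
A class in $H_1(\partial M)$ is {\it even} if its image in $H_1(M;\Z/2)$ is
zero. By duality, exactly one of the three non-zero classes in
$H_1(\partial M;\Z/2)$ is represented by even classes.
\end{defn}

\begin{defn}
A slope $\gamma$ is {\it singular} if there is a closed essential surface in
$M$ which compresses in $M(\gamma)$ and is incompressible in $M(\delta)$
whenever $\Delta(\gamma,\delta)>1$.
\end{defn}

A finite slope $\gamma$ has one of five {\it types}, according to the group
$\pi_1(M(\gamma))$. The table lists the images of the irreducible
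representations of this group in $PSL_2(\C)$, with one entry for each
character in the last three rows. See [BZ1], in particular Lemma 5.3 there.
We count the Klein four-group as dihedral.
\[
\begin{array}{c|l|l}
\text{type}&\text{images}&H_1(M(\gamma))\\ \hline
C&\text{none}&\text{cyclic}\\
D&\text{all dihedral}&\text{of even order}\\
T&A_4&\text{of odd order divisible by }3\\
O&S_4,\ \text{dihedral of order }6&\Z/2j,\ \gcd(j,6)=1\\
I&A_5,\ A_5&\text{of order prime to }30
\end{array}
\]

For a non-zero rational function $f$ on a smooth projective curve, $Z_x(f)$
and $\Pi_x(f)$ denote its orders of zero and of pole at $x$, and
$\ord_xf=Z_x(f)-\Pi_x(f)$. The curve may be disconnected, in which case
$\deg f$ is the sum of the degrees on the components. For two such functions
we consider the closed $1$-form
\[
\eta(f,g)=\log|f|\,d\arg g-\log|g|\,d\arg f .
\]
It is bimultiplicative and antisymmetric. We call it {\it exact} if it is
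exact on the complement of a finite set. A form whose pull-back to a finite
branched cover is exact is itself exact. If $\eta(f,g)$ is exact, then
integration around a small circle shows that
\begin{equation}\label{residue}
\bigl|\,(f^{\ord_xg}\,g^{-\ord_xf})(x)\,\bigr|=1\qquad\text{for every }x.
\end{equation}

We write $\mathcal D$ for the Bloch--Wigner dilogarithm. It is continuous on
the Riemann sphere, and it satisfies $d\mathcal D(z)=\eta(z,1-z)$,
$\mathcal D(\bar z)=-\mathcal D(z)$ and
$|\mathcal D(z)|\le\mathcal D(e^{\pi i/3})=1.0149\ldots$.

\section{Background Results on $PSL_2(\C)$-Character Varieties}
\label{background}

The character variety $X_{PSL_2}(M)$ is defined over $\Q$. Fix the character
of a discrete faithful representation. It is a simple point of a component
$X_0$, which is a curve. Let $X$ be the union of the images of $X_0$ under
the automorphisms of $\C$, so that $X$ is defined over $\Q$. Let $\tX$ be
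the disjoint union of the smooth projective models of the components of $X$,
and let $x_0\in\tX$ correspond to the chosen character.

For $\gamma\in H_1(\partial M)$ put $f_\gamma(\chi_\rho)=\tr^2\rho(\gamma)-4$.
This function is defined over $\Q$. If $\gamma\ne0$, it is non-constant on
every component of $\tX$ [CGLS, Proposition 1.1.1]. Choosing a common
eigenvector for the peripheral subgroup gives a double cover
$\widehat X\to\tX$, possibly branched or disconnected. It carries rational
functions $u_\gamma$, the squares of the eigenvalues, such that
\[
u_{\gamma+\delta}=u_\gamma u_\delta,\qquad f_\gamma=u_\gamma+u_\gamma^{-1}-2 .
\]
The covering involution inverts each $u_\gamma$.

\subsection*{Polar points}
Call $x\in\tX$ {\it polar} if some $f_\gamma$ has a pole at $x$. In that case
there is a non-zero homomorphism $\phi_x:H_1(\partial M)\to\Z$, given by the
order of $u_\gamma$ at a point above $x$, with
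$\Pi_x(f_\gamma)=|\phi_x(\gamma)|$. Its kernel is generated by a boundary
slope [BCSZ, Proposition 6.3], which we call the {\it slope of $x$}. Since no
$f_\gamma$ with $\gamma\neq0$ is constant, every component of $\tX$ contains
two polar points with different slopes.

\subsection*{Jumps}
Call $x\in\tX$ a {\it $\gamma$-jump} if $Z_x(f_\gamma)>Z_x(f_\delta)$ for
some slope $\delta$.

\begin{prop}\label{jump}
{\rm([BCSZ, Propositions 6.10 and 7.5]; see also [BZ1], [BB])}
Let $\gamma$ be a finite slope which is not singular, and let $x$ be a
$\gamma$-jump. Then $x$ lies over a simple point of $X_{PSL_2}(M)$. This
point is the character of an irreducible representation $\rho$ which factors
through $\pi_1(M(\gamma))$, and the cyclic group $\rho(\pi_1(\partial M))$ is
non-trivial. Moreover $Z_x(f_\gamma)=1$ if the image of $\rho$ is dihedral,
and $Z_x(f_\gamma)=2$ otherwise.
\end{prop}

We call $Z_x(f_\gamma)$ the {\it weight} of the jump, and the order of
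$\rho(\pi_1(\partial M))$ its {\it order}.

\begin{lemma}\label{orders}
Let $\gamma$, $x$ and $\rho$ be as in Proposition \ref{jump}.
\begin{enumerate}
\item[(1)] If the image of $\rho$ is dihedral, then $x$ has order $2$. Hence
every jump has order $2$, $3$, $4$ or $5$.
\item[(2)] If the image of $\rho$ is dihedral, or if $x$ has order $4$, then
$\gamma$ is even.
\item[(3)] If the image of $\rho$ is $A_5$, then there are exactly two
$\gamma$-jumps. They have the same order, and they are conjugate points
defined over $\Q(\sqrt5)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose the image is dihedral. Conjugate it so that a cyclic subgroup of
index $2$ is diagonal, and let $\epsilon:\pi_1(M)\to\{\pm1\}$ be the
corresponding homomorphism. Assume that $\epsilon$ is trivial on
$\pi_1(\partial M)$. By duality there is then a cocycle $v$ which represents
a non-zero class in $H^1(M;\C_\epsilon)$. The representations
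\[
g\mapsto\pm\,\mathrm{diag}(e^{zv(g)},e^{-zv(g)})\,\rho(g),\qquad z\in\C,
\]
normalize the diagonal group, and their characters vary with $z$. Since
$\chi_\rho$ is a simple point, these characters are Zariski dense in a
component of $X$. This is impossible, because each component contains a
Galois conjugate of a discrete faithful character. So $\epsilon$ is
non-trivial on $\pi_1(\partial M)$. The cyclic group
$\rho(\pi_1(\partial M))$ thus contains a non-diagonal element, and has
order $2$. This proves (1).

If $x$ has order $4$, then the image is $S_4$, and we let $\epsilon$ be the
composition of $\rho$ with the sign. In both cases of (2), $\epsilon$ is
non-trivial on $\pi_1(\partial M)$, and it kills $\gamma$ as well as the even
classes. Hence $\gamma$ is even.

For (3), an automorphism of $\C$ preserves $X$ and the set of
$\gamma$-jumps. If it changes the sign of $\sqrt5$, then it changes the
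value of $\chi_\rho$ on an element of order $5$ in the image. As $\gamma$ has
type $I$, there are only two characters available.
\end{proof}

\begin{lemma}\label{square}
If $\gamma$ is even, then $f_\gamma+4$ is the square of a regular function on
$X$ defined over $\Q$.
\end{lemma}

\begin{proof}
We can write $\gamma=g_1^2\cdots g_n^2$ in $\pi_1(M)$. Squaring defines a
morphism $PSL_2\to SL_2$. So the trace of
$\rho(g_1)^2\cdots\rho(g_n)^2\in SL_2(\C)$ is the required function.
\end{proof}

\subsection*{Volume}
The following properties of the volume of a representation are standard. The
formula for its derivative is due to Hodgson. See [CCGLS, \S4], [Dn1] and
[Fr].

\begin{prop}\label{volume}
There is a continuous function $\Vol$ on the set of irreducible characters in
$X$ with the following properties. It vanishes at characters of
representations with finite image, and $|\Vol(x_0)|=\vol(M)$. If
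$\{\gamma,\delta\}$ is a basis of $H_1(\partial M)$, then
$d\Vol=\pm\frac12\eta(u_\gamma,u_\delta)$ outside a finite set.
\end{prop}

\section{Two Ratios of Trace Functions}\label{ratios}

From now on $\alpha$ and $\beta$ are finite slopes with
$\Delta(\alpha,\beta)=3$. In particular $b_1(M)=1$. Every closed essential
surface in $M$ compresses in both $M(\alpha)$ and $M(\beta)$, so neither
slope is singular. By [CGLS, Theorem 2.0.3], a finite boundary slope is
singular. Hence neither $\alpha$ nor $\beta$ is a boundary slope.

After changing the sign of $\beta$ if necessary, we have $\beta=\alpha+3c$,
where $\{\alpha,c\}$ is a basis of $H_1(\partial M)$. Set
\[
a=\alpha+c,\qquad b=\alpha+2c,\qquad A=f_a/f_c,\qquad B=f_b/f_c .
\]
Exchanging $\alpha$ and $\beta$ exchanges $A$ and $B$, so every statement in
this section has a symmetric counterpart. The identity
$f_{\gamma+\delta}f_{\gamma-\delta}=(f_\gamma-f_\delta)^2$ gives
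\begin{equation}\label{basic}
(A-1)^2=B\,f_\alpha/f_c,\qquad (B-1)^2=A\,f_\beta/f_c .
\end{equation}
On $\widehat X$ define $\xi=u_c(1-u_a)/(u_c-1)$ and $\xi'=\xi/u_b$. Then
\begin{equation}\label{xi}
\xi\xi'=A,\quad(1-\xi)(1-\xi')=B,\quad
\frac{\xi}{\xi'}=u_b,\quad\frac{1-\xi}{1-\xi'}=u_a .
\end{equation}
Thus $\xi$ and $\xi'$ are the roots of $z^2-(A-B+1)z+A$, and we find
\begin{equation}\label{cosines}
f_b+4=\frac{(A-B+1)^2}{A},\qquad f_c+4=\frac{(A+B-1)^2}{AB}.
\end{equation}
Expanding by means of (\ref{xi}) also gives
\begin{equation}\label{dilog}
\eta(A,B)+\eta(u_b,u_a)=2\,d\bigl(\mathcal D(\xi)+\mathcal D(\xi')\bigr).
\end{equation}

\begin{lemma}\label{exact}\
\begin{enumerate}
\item[(1)] The form $\eta(A,B)$ is exact, so that {\rm(\ref{residue})} holds
for $A$ and $B$.
\item[(2)] There is a non-real number $\xi_0$ with $A(x_0)=\xi_0^2$ and
$B(x_0)=(1-\xi_0)^2$.
\item[(3)] Let $\Phi$ be a continuous function on the component of $\tX$
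containing $x_0$, with $d\Phi=\frac12\eta(A,B)$. If $\Phi$ vanishes at some
$\alpha$- or $\beta$-jump, then
$\vol(M)=|2\mathcal D(\xi_0)-\Phi(x_0)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (\ref{dilog}) and Proposition \ref{volume}. As we
approach $x_0$, the functions $u_a$ and $u_c$ tend to $1$, and
$\log u_a/\log u_c$ tends to the shape of the cusp [NeZ], which is not real.
Both $\xi$ and $\xi'$ tend to the negative $\xi_0$ of this number. This
proves (2).

For (3), the function $\mathcal D(\xi)+\mathcal D(\xi')-\Phi$ differs from
$\pm\Vol$ by a constant. At a jump $A$ and $B$ are real, so $\xi$ and $\xi'$
are real or complex conjugate, and $\mathcal D(\xi)+\mathcal D(\xi')=0$.
Since $\Vol$ vanishes there as well, the constant is zero.
\end{proof}

We write the slope of a polar point $x$ as $\alpha+r_xc$, with
$r_x\in\Q\cup\{\infty\}$. Then $r_x\ne0,3$. Put $q_x=\Pi_x(f_c)$. If
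$r_x\ne\infty$, then
\[
\Pi_x(f_{\alpha+nc})=q_x\,|n-r_x|\qquad(n\in\Z).
\]
If $r_x=\infty$, then $q_x=0$ and $\Pi_x(f_{\alpha+nc})$ is a positive
constant. It follows that $A$ has a zero or a pole at $x$ unless $r_x=2$.
Consequently $A$, and likewise $B$, is non-constant on every component.

\begin{lemma}\label{local}
Every $\alpha$-jump is a zero of $A-1$. If $x\in\tX$ and $A(x)\ne0,\infty$,
then one of the following holds.
\begin{enumerate}
\item[(1)] $x$ is an $\alpha$-jump of order $3$, $4$ or $5$. Then $A-1$ has a
simple zero at $x$, and $B(x)$ equals $1$, $2$ or $(3\pm\sqrt5)/2$
respectively.
\item[(2)] $x$ is an $\alpha$-jump of order $2$ and weight $e$. Then
$\ord_x(A-1)\ge e$ and $\ord_xB=2\ord_x(A-1)-e$. Moreover
$\ord_x(f_c+4)\ge e$.
\item[(3)] $x$ is not an $\alpha$-jump. Then $\ord_xB\ge2\ord_x(A-1)$, and the
inequality is strict if $x$ is polar.
\end{enumerate}
In particular, $B$ can have a pole only where $A$ is $0$ or $\infty$.
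\end{lemma}

\begin{proof}
At an $\alpha$-jump we have $u_a=u_c\ne1$ and $u_b=u_c^2$, where $u_c$ is a
root of unity whose order is that of the jump. Hence $A=1$ and $B=f_c+4$
there. Now (1) follows from (\ref{basic}), since the weight is $2$ by Lemma
\ref{orders}.

At a jump of order $2$ we have $B(x)=0$, and (\ref{basic}) reads
$2\ord_x(A-1)=\ord_xB+e$. As $e\le2$, this gives $\ord_x(A-1)\ge e$. Hence
$\ord_x(A+B-1)\ge\ord_x(A-1)$, and (\ref{cosines}) yields the last claim of
(2).

If $x$ is neither a jump nor polar, then $\ord_x(f_\alpha/f_c)\le0$. If $x$ is
polar, then $r_x=2$ and $\ord_x(f_\alpha/f_c)=-q_x<0$. So (3) also follows
from (\ref{basic}).
\end{proof}

Let $h_\alpha$ be the number of $\alpha$-jumps of order at least $3$, and let
$n_\alpha$ be the total weight of the $\alpha$-jumps of order $2$. Define
$h_\beta$ and $n_\beta$ in the same way. Count the zeros of $A-1$, and the
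zeros of $B$ among them, and then do the same for $B-1$ and $A$. By Lemma
\ref{local} there are integers $k_\alpha,k_\beta\ge0$ such that
\begin{equation}\label{degrees}
\begin{aligned}
\deg A&=h_\alpha+n_\alpha+k_\alpha,&\qquad \deg B&\ge n_\alpha+2k_\alpha,\\
\deg B&=h_\beta+n_\beta+k_\beta,&\qquad \deg A&\ge n_\beta+2k_\beta .
\end{aligned}
\end{equation}
Adding, we obtain
\begin{equation}\label{hk}
k_\alpha+k_\beta\le h_\alpha+h_\beta .
\end{equation}
We say that $X$ is {\it critical} if equality holds here. Let
$N=2h_\alpha+n_\alpha+2h_\beta+n_\beta$ be the sum of the weights of the
$\alpha$-jumps and the weights of the $\beta$-jumps. For a polar point $x$
put $p_x=\min\{\Pi_x(f_\alpha),\Pi_x(f_\beta)\}\ge1$.

\begin{lemma}\label{critical}
Suppose that $X$ is critical. Then no polar point has $r_x\in[0,3]$, and the
following hold.
\begin{enumerate}
\item[(1)] $\deg f_c\ge n_\alpha+n_\beta$, $\ h_\alpha+h_\beta\ge2$ and
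$N\ge6$.
\item[(2)] If $N=8$, then $\deg f_c+2\sum p_x=8$, and $A$ and $B$ have poles
only at polar points. At such a point $(\Pi_x(A),\Pi_x(B))$ equals
$(p_x+q_x,p_x)$ if $3<r_x<\infty$, and equals $(p_x,p_x+q_x)$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Both inequalities in (\ref{degrees}) are equalities. By Lemma
\ref{local}(3), neither $A$ nor $B$ can then vanish at a polar point. But $A$
vanishes there if $0<r_x<2$, and $B$ does if $1<r_x<3$. So $r_x\notin[0,3]$,
and therefore
\[
\Pi_x(f_\alpha)+\Pi_x(f_\beta)=3q_x+2p_x .
\]

A zero of $f_c$ is not a jump for $\alpha$ or $\beta$, so $f_\alpha$ and
$f_\beta$ vanish to the same order there, and this order is at most that of
$f_c$. Let $j\ge0$ be the sum of $Z_x(f_c)-Z_x(f_\alpha)$ over the zeros of
$f_c$. Counting zeros gives $\deg f_\alpha=\deg f_c+2h_\alpha+n_\alpha-j$,
and similarly for $\beta$. Comparing with the count of poles, we get
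\begin{equation}\label{count}
\deg f_c+2j+2\sum p_x=N .
\end{equation}

There are at least two polar points, so $\sum p_x\ge2$. All the $f_\gamma$
vanish at $x_0$ and at its complex conjugate, so $\deg f_c\ge j+2$. No point
is a jump of order $2$ for both $\alpha$ and $\beta$, because
$\beta-\alpha=3c$. Hence Lemma \ref{local}(2) gives
$\deg f_c\ge n_\alpha+n_\beta$. Now (1) follows from (\ref{count}).

If $N=8$, then $3j+6\le8$, so $j=0$. Thus $f_c$ does not vanish at any polar
point, and elsewhere it vanishes to no higher order than $f_a$ and $f_b$.
This gives (2).
\end{proof}

\begin{cor}\label{somejump}
We have $h_\alpha+h_\beta\ge1$. If equality holds, then
$k_\alpha=k_\beta=0$.
\end{cor}

\begin{proof}
If $h_\alpha+h_\beta\le1$, then (\ref{hk}) is strict by Lemma
\ref{critical}(1).
\end{proof}

\section{Preliminary Reductions}\label{reductions}

The classes $\alpha$, $\beta$ and $c$ are distinct modulo $2$, so exactly one
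of them is even. By symmetry we may assume that it is $\alpha$ or $c$. We
treat these possibilities in the next two propositions.

\begin{prop}\label{alphaeven}
If $\alpha$ is even, then $\tX$ is a projective line, with a coordinate $s$
such that $A=s^2$ and either $B=(1-s)/s^2$ or $B=(1-s^2)/s$.
\end{prop}

\begin{prop}\label{ceven}
If $c$ is even, then $AB=1$ on $X_0$.
\end{prop}

We also need the following theorem of Gabai, Meyerhoff and Milley, which
extends that of Cao and Meyerhoff [CM].

\begin{thm}\label{census}{\rm([GMM], [Mi])}
If $\vol(M)\le2.848$, then $M$ is one of the following ten manifolds.
\[
\begin{array}{l|l}
\text{\rm manifolds}&\text{\rm volume}\\ \hline
m003,\ m004&2.0298\ldots\\
m006,\ m007&2.5689\ldots\\
m009,\ m010&2.6667\ldots\\
m011&2.7818\ldots\\
m015,\ m016,\ m017&2.8281\ldots
\end{array}
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{three}]
The components of $X$ are conjugate, so by Corollary \ref{somejump} each
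contains a jump of order at least $3$. At such a jump $A$ is real and
positive. We apply Lemma \ref{exact}(3) to each of the three curves in
Propositions \ref{alphaeven} and \ref{ceven}.

Suppose that $AB=1$. Then we may take $\Phi=0$. We have
$\xi_0(1-\xi_0)=\pm1$, and since $\xi_0$ is not real, $\xi_0=e^{\pm\pi i/3}$.
Thus $\vol(M)=2\mathcal D(e^{\pi i/3})=2.0298\ldots$, and $M$ is $m003$ or
$m004$. The meridian is the only finite slope of $m004$ [Th], so $M$ is
$m003$.

Suppose that $A=s^2$ and $B=(1-s^2)/s$. Then
$\eta(A,B)=\eta(s^2,1-s^2)$, and we may take $\Phi=\frac12\mathcal D(s^2)$.
At $x_0$ we have $s=\pm\xi_0$, so $1+\xi_0=\pm\xi_0(1-\xi_0)$. The non-real
solutions are $\xi_0=\pm i$. Hence $\vol(M)=2\mathcal D(i)=1.83\ldots$, which
contradicts Theorem \ref{census}.

Finally suppose that $A=s^2$ and $B=(1-s)/s^2$. Then
$\eta(A,B)=2\eta(s,1-s)$, and we may take $\Phi=\mathcal D(s)$. If
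$s(x_0)=\xi_0$, then $\vol(M)=|\mathcal D(\xi_0)|<2$, which is impossible.
So $s(x_0)=-\xi_0$, and
\[
\xi_0^2(1-\xi_0)^2=1+\xi_0 .
\]
This quartic has two real roots, and its other roots are approximately
$0.29342\pm1.00144\,i$. For the root in the upper half-plane we have
$\mathcal D(\xi_0)\approx0.9917$ and $\mathcal D(-\xi_0)\approx-0.7983$.
Therefore
\[
\vol(M)=|2\mathcal D(\xi_0)-\mathcal D(-\xi_0)|\approx2.782,
\]
and $M$ is $m011$ by Theorem \ref{census}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{five}]
By [BZ3, Theorem 1.1] and Theorem \ref{three}, any two finite slopes have
distance at most $2$. Distinct finite slopes therefore determine distinct
lines in $H_1(\partial M;\Z/3)$, and there are four such lines.
\end{proof}

\section{Proof of Proposition \ref{alphaeven}}\label{proofone}

In this section $\alpha$ is even, and hence so is $b$. By Lemma \ref{square}
and (\ref{cosines}), $A=s^2$ for a rational function $s$ defined over $\Q$. In
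particular $A$ has even order at every point, and $\deg A$ is even.

\begin{lemma}\label{typesone}\
\begin{enumerate}
\item[(1)] $h_\alpha\le1$. If $h_\alpha=1$, then this jump has order $4$,
$n_\alpha\le1$, and $\beta$ has type $C$ or $I$.
\item[(2)] Either $h_\beta=0$, or there are exactly two $\beta$-jumps and both
have order $5$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $H_1(M(\alpha);\Z/2)=H_1(M;\Z/2)\ne0$, so $\alpha$ has type $C$, $D$
or $O$. Suppose it has type $O$. Then $H_1(M;\Z/2)=\Z/2$ is generated by
$\beta$, so $H_1(M(\beta);\Z/2)=0$. Since $\beta\equiv\alpha$ modulo $3$, we
also have $H_1(M(\beta);\Z/3)=0$. Thus $\beta$ has type $C$ or $I$.

A jump of order $3$ for one of $\alpha,\beta$ is a jump for both. It is not
dihedral, so $\alpha$ would have type $O$ and the image would be $S_4$. Then
$\beta$ would have type $O$, which we have just excluded. So there are no
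jumps of order $3$. Both assertions now follow from Lemma \ref{orders} and
the table in Section \ref{notation}.
\end{proof}

\setcounter{case}{0}
\begin{case}$h_\beta=0$.\end{case}

By Corollary \ref{somejump}, $h_\alpha=1$ and $k_\alpha=k_\beta=0$. Then
$\deg A=1+n_\alpha$ is even, so it equals $2$. Also $\deg B=n_\beta$ is
positive, and $\beta$ has type $C$ or $I$, so $n_\beta=4$. This contradicts
$\deg A\ge n_\beta$.

\begin{case}$h_\beta=2$.\end{case}

Here $n_\beta=0$ and $\deg B=2+k_\beta$. We first show that $\deg A=2$.
Suppose instead that $\deg A\ge4$.

If $h_\alpha=1$, then $k_\alpha\ge2$. So $k_\beta\le1$ by (\ref{hk}), and
$\deg B\le3<2k_\alpha$, contrary to (\ref{degrees}).

If $h_\alpha=0$, then (\ref{degrees}) gives
\[
\deg A=n_\alpha+k_\alpha\le\deg B-k_\alpha=2+k_\beta-k_\alpha
\le2+\tfrac12\deg A-k_\alpha .
\]
Hence $\deg A=4$, $k_\alpha=0$, $k_\beta=2$ and $n_\alpha=4$. So $X$ is
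critical, $N=8$ and $\deg B=4$. By Lemma \ref{critical}, $\deg f_c\ge4$, and
there are exactly two polar points, each with $p_x=1$. As $\Pi_x(A)$ is even,
both satisfy $3<r_x<\infty$. But then $\deg B=2$, a contradiction.

Thus $\deg A=2$, so $\tX$ is a projective line with coordinate $s$. Also
$k_\beta\le1$, so $\deg B\le3$. By Lemma \ref{local}, $B$ is a Laurent
polynomial in $s$. By the symmetric form of that lemma, $B-1$ has simple
zeros at the two $\beta$-jumps, and has no other zero except possibly $s=0$.
At the $\beta$-jumps $s$ takes conjugate values with $s^2=(3\pm\sqrt5)/2$.
After changing the sign of $s$ if necessary, we therefore have
\[
B=1+\lambda s^k(s^2+s-1),\qquad\lambda\in\Q^*,\quad-2\le k\le1 .
\]
The lower bound on $k$ holds because $B(\infty)\ne1$.

At $s=\pm1$ we have $A=1$. By Lemmas \ref{local} and \ref{typesone}, each of
\[
B(1)=1+\lambda,\qquad B(-1)=1-(-1)^k\lambda
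\]
is $0$ or $2$, and at most one is $2$. So $\lambda=\pm1$, and $\lambda=-1$ if
$k$ is odd. This leaves six functions:
\[
\begin{array}{ccc}
(1-s)(2+s),&\dfrac{(2s-1)(s+1)}{s^2},&s(s+1),\\[3mm]
(1-s)(1+s)^2,&\dfrac{1-s}{s^2},&\dfrac{1-s^2}{s}.
\end{array}
\]
The first two vanish at a point where $A$ equals $4$ or $1/4$, contrary to
(\ref{residue}). For the next two we solve $B(\pm\xi_0)=(1-\xi_0)^2$. The
solutions lie in $\{1/3,1\}$ and in $\{-3,0,1\}$ respectively, contrary to
Lemma \ref{exact}(2). The last two are those in the proposition. \qed

\section{Proof of Proposition \ref{ceven}}\label{prooftwo}

In this section $c$ is even. By Lemma \ref{square} and (\ref{cosines}) there
are rational functions $T$ and $Y$, defined over $\Q$, such that
\begin{equation}\label{TY}
T^2=f_c+4,\qquad Y^2=AB,\qquad A+B=TY+1 .
\end{equation}
We are free to change the signs of $T$ and $Y$ simultaneously. At $x_0$ we
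have $T=\pm2$ and $\xi_0^2-\xi_0=TY/2$. Since $\xi_0$ is not real, we obtain
two restrictions:
\begin{gather}
\text{if $Y(x_0)$ is real, then $1+2TY<0$ at $x_0$;}\label{nonreal}\\
\text{$A/B$ is not a positive constant on $X_0$.}\label{notratio}
\end{gather}

\begin{lemma}\label{typestwo}
After exchanging $\alpha$ and $\beta$ if necessary, one of the following
holds.
\begin{enumerate}
\item[(1)] $\deg A=\deg B=1$, and there is a jump of order $3$.
\item[(2)] $\deg A=k_\alpha=1$, $\deg B=2$, and there are two $\beta$-jumps of
order $5$.
\item[(3)] Each of $\alpha$ and $\beta$ has exactly two jumps. These all have
order $3$ or all have order $5$, and $(k_\alpha,k_\beta)$ is $(0,0)$, $(1,0)$
or $(1,1)$.
\item[(4)] $X$ is critical, $N=8$, $\deg A=\deg B=4$, and there are two
$\beta$-jumps of order $3$ or $5$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{orders}, no jump is dihedral or of order $4$. So each of
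$\alpha,\beta$ has at most one jump, or else two jumps with image $A_5$. By
Corollary \ref{somejump} we may assume that $h_\beta\ge1$.

Suppose there is a jump of order $3$. It is a jump for both slopes, so
$n_\alpha=n_\beta=0$ and $h_\alpha=h_\beta\in\{1,2\}$. If the common value is
$1$, then (\ref{degrees}) gives $k_\alpha=k_\beta\in\{0,1\}$. Since $N=4$,
Lemma \ref{critical}(1) excludes $k_\alpha=k_\beta=1$, and (1) holds.

Suppose there is no jump of order $3$. Then $\beta$ has two jumps of order
$5$, and has type $I$. The classes $\alpha$ and $\beta$ differ by $3c$, so
they have the same image in $H_1(M;\Z/2)$ and in $H_1(M;\Z/3)$. Hence
$\alpha$ has type $C$ or $I$. If $\alpha$ has no jumps, then (\ref{degrees})
reads $2+k_\beta\ge2k_\alpha\ge4k_\beta$ with $k_\alpha=\deg A\ge1$, and (2)
holds. If $\alpha$ has two jumps of order $2$, then
$2+k_\beta\ge4+2k_\alpha$. With (\ref{hk}) this gives
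$(k_\alpha,k_\beta)=(0,2)$, and (4) holds.

In the remaining cases $h_\alpha=h_\beta=2$, all the jumps have the same
order, and $n_\alpha=n_\beta=0$. Then $2+k_\alpha\ge2k_\beta$ and
$2+k_\beta\ge2k_\alpha$. Either $k_\alpha,k_\beta\le1$, which gives (3), or
$k_\alpha=k_\beta=2$, which gives (4).
\end{proof}

We take the four possibilities in turn.

\setcounter{case}{0}
\begin{case}Lemma \ref{typestwo}(1) holds.\end{case}

Here $A$ is a coordinate on $\tX$, and $AB$ is a square of a rational
function. Hence $B$ has the same zero and pole as $A$ or as $1/A$. Since
$A=B=1$ at the jump, either $B=A$ or $AB=1$. The former is excluded by
(\ref{notratio}).

\begin{case}Lemma \ref{typestwo}(2) holds.\end{case}

Again $A$ is a coordinate. By Lemma \ref{local}, $B$ has a double zero at
$A=1$, and has poles only at $A=0,\infty$. Since $AB$ is a square,
$B=\lambda(A-1)^2/A$. At the $\beta$-jumps $B=1$ and $A^2-3A+1=0$, so
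$\lambda=1$. Then $\xi_0^2(1-\xi_0)^2=(1-\xi_0^2)^2$, which forces $\xi_0$ to
be real. So this case does not occur.

\begin{case}Lemma \ref{typestwo}(3) holds.\end{case}

Pass to the double cover of $\tX$ on which $s=\sqrt A$ is defined, and put
$t=Y/s$. Then $t^2=B$ and $st=Y$, and the degrees of $s$ and $t$ on the cover
are $\deg A$ and $\deg B$. Let $G\in\Q[s,t]$ define the image of the cover
under $(s,t)$, counted with multiplicity. It has degree $2+k_\beta$ in $s$ and
degree $2+k_\alpha$ in $t$. For each number $s_1$, the roots of $G(s_1,t)$ are
the finite values of $t$ at the zeros of $s-s_1$, with multiplicity, and
similarly with $s$ and $t$ exchanged. The polynomial $G$ has the following
properties.

\begin{enumerate}
\item[(a)] Its monomials all have even degree or all have odd degree. We say
that $G$ is {\it even} or {\it odd} accordingly.
\item[(b)] Its leading coefficient with respect to either variable is a
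monomial in the other.
\item[(c)] $G(s,0)$ and $G(0,t)$ are non-zero, and are divisible by
$(s^2-1)^{k_\alpha}$ and $(t^2-1)^{k_\beta}$ respectively. Their non-zero
roots have modulus $1$.
\item[(d)] Up to non-zero constants,
\[
G(1,t)=t^{k_\alpha}(t^2+\mu t+\nu),\qquad
G(s,1)=s^{k_\beta}(s^2+\mu's+\nu),
\]
where $\mu'=\pm\mu$. Here $(\mu,\nu)=(\pm1,-1)$ if the jumps have order $5$,
and $(\mu,\nu)=(\pm2,1)$ if they have order $3$.
\end{enumerate}

Indeed, (a) holds because the covering involution changes the signs of $s$
and $t$. Property (b) is the last sentence of Lemma \ref{local}. Property (c)
follows from Lemma \ref{local}(3) and (\ref{residue}). Property (d) follows
from Lemma \ref{local}(1), since the values of $Y$ at the two jumps of either
slope are conjugate over $\Q$. Changing the signs of $T$ and $Y$ replaces $t$
by $-t$.

\begin{subcase}$(k_\alpha,k_\beta)=(0,0)$.\end{subcase}

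If $G$ is odd, write $G=c_1s+c_2t+c_3s^2t+c_4st^2$. By (d),
\[
c_1=\nu c_4,\qquad c_2=\nu c_3,\qquad c_1+c_4=\mu'c_3\ne0 .
\]
So $\nu=1$ and $c_3=\pm c_4$, and $G$ is a multiple of $(s\pm t)(1\pm st)$.
By (\ref{notratio}), $AB=1$ on $X_0$.

If $G$ is even, write $G=c_0+c_1s^2+c_2t^2+c_3st+c_4s^2t^2$. If $c_4\ne0$,
then $c_1=c_2=0$ by (b). So $AB$ is constant on $X_0$, and it equals $1$ or
$(3\pm\sqrt5)/2$ by (d). Applying (\ref{residue}) at a zero of $A$ shows that
$AB=1$. If $c_4=0$, normalize $c_2=1$. Then (d) gives
\[
c_3=\mu,\qquad c_1=\pm1,\qquad c_0+c_1=\nu,\qquad c_0+1=\nu c_1 .
\]
Hence $c_0=0$ or $c_0=-2$. In the first case $s/t$ is a real constant on each
component, contrary to (\ref{notratio}). In the second case
$G(0,t)=t^2-2$, contrary to (c).

\begin{subcase}$(k_\alpha,k_\beta)=(1,0)$.\end{subcase}

By (c) we may normalize so that $G(s,0)=s^2-1$. Then (a) and (b) give
\[
G=s^2-1+c_1st+c_2t^2+c_3st^3 .
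\]
By (d), $c_2=1+\nu$ and $c_2=\mu c_3\ne0$. So $G(0,t)=2t^2-1$, contrary to
(c).

\begin{subcase}$(k_\alpha,k_\beta)=(1,1)$.\end{subcase}

If $G$ is odd, then by (b) and (c) we may write
\[
G=s^3-s+\lambda(t^3-t)+c_1s^2t+c_2st^2,\qquad\lambda\ne0 .
\]
By (d), $c_2=1+\nu=\lambda\mu\ne0$ and $c_1-\lambda=\lambda\nu$. Thus
$\nu=1$, $c_2=2$, $\lambda=\pm1$ and $c_1=2\lambda$. After changing the sign
of $t$ if necessary, $G=(s+t)(s^2+st+t^2-1)$. So $A=B$ or $T=-1$ on $X_0$,
and both are impossible.

Hence $G$ is even, and by (c) we may write
\[
G=s^2+t^2-1+c_0st+c_1s^3t+c_2st^3+c_3s^3t^3+c_4s^2t^2 .
\]
By (b), $c_1c_3=c_2c_3=0$. By (d),
\begin{equation}\label{coeffs}
\begin{aligned}
1+c_4&=\mu(c_2+c_3)=\mu'(c_1+c_3),\\
c_0+c_1&=\nu(c_2+c_3),\qquad c_0+c_2=\nu(c_1+c_3).
\end{aligned}
\end{equation}

Suppose that $c_3\ne0$, so that $c_1=c_2=0$. The curve $G=0$ has a branch on
which $s\to\infty$, $t\to0$ and $st^3\to-1/c_3$. So $c_3=\pm1$ by
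(\ref{residue}), and we may assume that $c_3=1$. By (\ref{TY}) and
(\ref{coeffs}), the equation $G=0$ becomes
\begin{equation}\label{family1}
T=-\nu-(\mu-1)Y-Y^2 .
\end{equation}

Suppose that $c_3=0$. Then $c_1=\pm c_2\ne0$. There is a branch on which
$s\to\infty$, $t\to0$ and $st\to-1/c_1$, so $c_1=\pm1$ by (\ref{residue}). We
may assume that $c_2=1$.

If $c_1=-1$, then (\ref{coeffs}) gives $\nu=-1$, $c_0=0$ and
$c_4\in\{0,-2\}$. When $c_4=-2$ there is a branch on which $s,t\to\infty$ and
$t/s\to1+\sqrt2$, contrary to (\ref{residue}). When $c_4=0$ we have
\[
G=-(s^2-st-1)(t^2+st-1).
\]
Substituting $s=\xi_0$ and $t=\pm(1-\xi_0)$ in either factor gives only real
solutions, contrary to Lemma \ref{exact}(2). So $c_1=1$, and the equation
$G=0$ becomes
\begin{equation}\label{family2}
(1+Y)\,T=-\nu-(\mu-1)Y .
\end{equation}

Equations (\ref{family1}) and (\ref{family2}) describe eight curves. Three of
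those in (\ref{family2}) are disposed of at once.
\begin{itemize}
\item If $(\mu,\nu)=(2,1)$, then $(1+Y)(1+T)=0$. As $T$ is not constant,
$AB=1$.
\item If $(\mu,\nu)=(-1,-1)$, then $T=(1+2Y)/(1+Y)$. So $(T,Y)=(-2,-3/4)$ at
$x_0$, contrary to (\ref{nonreal}).
\item If $(\mu,\nu)=(-2,1)$, then $T=(3Y-1)/(1+Y)$. So $(T,Y)$ is $(2,3)$ or
$(-2,-1/5)$ at $x_0$, contrary to (\ref{nonreal}).
\end{itemize}

We show that $\eta(A,B)$ is not exact on the other five. Put $P=Y/B$. Then
$A=PY$ and $\eta(A,B)=2\eta(P,Y)$. By (\ref{TY}), the image of $\tX$ in the
$(P,Y)$-plane is the curve $P+P^{-1}=g(Y)$, where $g=T+1/Y$. The five
functions $g$ are listed below, each with a real interval $J$.
\[
\begin{array}{c|l|l}
&g(Y)&J\\ \hline
1&1-Y^2+1/Y&(0,\infty)\\
2&1+2Y-Y^2+1/Y&(1,\infty)\\
3&-1-Y-Y^2+1/Y&(0,1]\\
4&-1+3Y-Y^2+1/Y&[1,\infty)\\
5&1/(1+Y)+1/Y&(-1,0)
\end{array}
\]
In each row $g'<0$ on the interior of $J$, and $g(J)\supset[-2,2]$. Let
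$y:[-2,2]\to J$ be the inverse function. Then
\[
\theta\mapsto(P,Y)=\bigl(e^{i\theta},\,y(2\cos\theta)\bigr),\qquad
0\le\theta\le2\pi,
\]
is a loop in the curve. The curve is smooth along the loop, except at
$P=Y=1$ in row 4, where $g-2=-(Y-1)^3/Y$ and the singularity has a single
branch. So the loop lifts to the normalization, and exactness of $\eta(P,Y)$
gives
\[
\int_0^\pi\log|y(2\cos\theta)|\,d\theta=0 .
\]
In rows 2--5 the integrand has constant sign and is not identically zero. In
row 1 we have $g(1)=1$, $g(2/3)>2$ and $g(3/2)>-1$. Hence $y(v)>1$ for $v<1$,
and $y(v)y(-v)>\frac23\cdot\frac32=1$ for $1\le v\le2$. So the integral is
positive. In every row we have a contradiction.

\begin{case}Lemma \ref{typestwo}(4) holds.\end{case}

We apply Lemma \ref{critical}(2). Since $\deg A=\deg B$, the sum of the $q_x$
over the polar points with $r_x<0$ equals the sum over those with
$3<r_x<\infty$. Each $q_x$ is even, because $f_c+4=T^2$, and
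$\sum q_x=\deg f_c>0$. Hence $\deg f_c\ge4$. It follows that there are exactly
two polar points, each with $p_x=1$ and $q_x=2$, and that $r_x$ takes the
values $-1/2$ and $7/2$. At these points $(A,B)$ has poles of orders $(1,3)$
and $(3,1)$. So $T$ has simple poles there, $Y$ has double poles there, and
neither has any other pole. In particular $\deg T=2$.

We claim that $Y$ is a quadratic polynomial in $T$. On $\widehat X$ put
$m=(1+u_c)/T$ and $\ell=u_am$. Then $m^2=u_c$, $m+m^{-1}=T$ and
$\ell^2=u_{a+b}$. The function $L=\ell+\ell^{-1}$ descends to $\tX$, and
$TL=f_a+f_b+4$. With (\ref{TY}) and the identity
$f_{a+b}f_c=(f_a-f_b)^2$, this gives
\begin{equation}\label{L}
L=T+(T^2-4)Y,\qquad L^2-4=(A-B)^2(T^2-4).
\end{equation}
The map $m:\widehat X\to\mathbb P^1$ has degree $2$, with one simple zero over
each polar point. At these zeros $\ell$ has order $3-2r_x$, that is, $4$ and
$-4$. Moreover $\ell$ has no zero or pole where $m\ne0,\infty$. So the norm of
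$\ell$ under the map $m$ is constant. Where $m=1$ we have $T=2$, so $L=2$ and
$\ell=1$. The norm is therefore $1$, and $L$ is the trace of $\ell$. Thus $L$
is a rational function of $m$, and hence of $T$. By (\ref{L}) the same is true
of $Y$, and the claim follows by comparing poles.

By (\ref{TY}) we have $(A-1)(B-1)=Y(Y-T)$. If the two $\beta$-jumps have order
$5$, then $Y=T$ at both, and $T$ takes conjugate values with
$T^2=(3\pm\sqrt5)/2$. If they have order $3$, then $T$ takes the same value
$\pm1$ at both, so $T$ is unramified over this value. In that case
$(A-1)(B-1)$ has a double zero at each of them. We conclude that
\[
Y=T+\lambda R(T),\qquad R=T^2\pm T-1\ \text{ or }\ R=(T\pm1)^2,\qquad
\lambda\in\Q^* .
\]
At the polar point with $r_x=-1/2$ we have $B\sim TY$ and $A\sim Y/T$, so
$A^3/B$ tends to $\lambda^2$. By (\ref{residue}), $\lambda=\pm1$. Changing the
signs of $T$ and $Y$ if necessary, we may assume that $\lambda=1$.

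Now $1+2TY$ equals $9+4R(2)>0$ at $T=2$, and equals $9-4R(-2)$ at $T=-2$. So
(\ref{nonreal}) leaves only $R=(T-1)^2$ and $R=T^2-T-1$. For both we use the
formula
\[
(A-B)^2=(TY+1-2Y)(TY+1+2Y).
\]

If $R=(T-1)^2$, then the first factor is $(T-1)^3$, and the second is
non-zero at $T=1$. As $A-B$ is a rational function on $\tX$, the function $T$
is ramified over $1$. We saw above that it is not.

If $R=T^2-T-1$, then $Y=T^2-1$. The first factor is $1+(2-T)(1-T^2)$, which is
positive on $[-1,1]$. The second is $T^3+2T^2-T-1$. It has simple roots
$T_1\in(-1,0)$ and $T_2\in(0,1)$, and is negative between them. By (\ref{L}),
the polynomial $L^2-4$ is positive on $(T_1,T_2)$ and has simple zeros at the
endpoints.

Consider the image of $\widehat X$ in the $(m,\ell)$-plane, which is the curve
$\ell+\ell^{-1}=L(m+m^{-1})$. Let $m=e^{i\theta}$ with $0<\theta<\pi$. Let
$2\cos\theta$ run from $T_1$ to $T_2$ with $|\ell|\ge1$, and then back with
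$|\ell|\le1$. This describes a loop in the smooth part of the curve. Along it
$\eta(\ell,m)=\log|\ell|\,d\theta$, which has constant sign and is not
identically zero. But $2\eta(\ell,m)=\eta(u_a,u_c)$ is exact by Proposition
\ref{volume}. This contradiction shows that Case 4 does not occur.

In every case which can occur we have found that $AB=1$ on $X_0$. This proves
Proposition \ref{ceven}. \qed

\vspace{8mm}
\noindent{\large\bf References}

{\small
\medskip\noindent[BB] L. Ben Abdelghani and S. Boyer, {\it A calculation of
the Culler--Shalen seminorms associated to small Seifert Dehn fillings},
Proc. London Math. Soc. {\bf 83} (2001), 235--256.

\noindent[BCSZ] S. Boyer, M. Culler, P. Shalen and X. Zhang, {\it
Characteristic subsurfaces, character varieties and Dehn fillings}, Geom.
Topol. {\bf 12} (2008), 233--297. Numbering as in the arXiv version of
November 2006.

\noindent[BR] D. Boyd and F. Rodriguez-Villegas, {\it Mahler's measure and the
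dilogarithm (II)}, with an appendix by N. Dunfield, arXiv:math/0308041.

\noindent[BZ1] S. Boyer and X. Zhang, {\it Finite Dehn surgery on knots},
J. Amer. Math. Soc. {\bf 9} (1996), 1005--1050.

\noindent[BZ2] ---, {\it On Culler--Shalen seminorms and Dehn filling}, Ann.
of Math. {\bf 148} (1998), 737--801.

\noindent[BZ3] ---, {\it A proof of the finite filling conjecture}, J. Diff.
Geom. {\bf 59} (2001), 87--176.

\noindent[CCGLS] D. Cooper, M. Culler, H. Gillet, D. Long and P. Shalen, {\it
Plane curves associated to character varieties of $3$-manifolds}, Invent.
Math. {\bf 118} (1994), 47--84.

\noindent[CDW] P. Callahan, J. Dean and J. Weeks, {\it The simplest hyperbolic
knots}, J. Knot Theory Ramifications {\bf 8} (1999), 279--297.

\noindent[CGLS] M. Culler, C. Gordon, J. Luecke and P. Shalen, {\it Dehn
surgery on knots}, Ann. of Math. {\bf 125} (1987), 237--300.

\noindent[CM] C. Cao and G. R. Meyerhoff, {\it The orientable cusped
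hyperbolic $3$-manifolds of minimum volume}, Invent. Math. {\bf 146} (2001),
451--478.

\noindent[Dn1] N. Dunfield, {\it Cyclic surgery, degrees of maps of character
curves, and volume rigidity for hyperbolic manifolds}, Invent. Math.
{\bf 136} (1999), 623--657.

\noindent[Dn2] ---, {\it A census of exceptional Dehn fillings}, in Characters
in low-dimensional topology, Contemp. Math. {\bf 760} (2020), 143--155.

\noindent[Fr] S. Francaviglia, {\it Hyperbolic volume of representations of
fundamental groups of cusped $3$-manifolds}, Int. Math. Res. Not. (2004),
425--459.

\noindent[GHMTY] D. Gabai, R. Haraway, R. Meyerhoff, N. Thurston and
A. Yarmola, {\it Hyperbolic $3$-manifolds of low cusp volume},
arXiv:2109.14570.

\noindent[GMM] D. Gabai, R. Meyerhoff and P. Milley, {\it Minimum volume
cusped hyperbolic three-manifolds}, J. Amer. Math. Soc. {\bf 22} (2009),
1157--1215.

\noindent[Go] C. McA. Gordon, {\it Dehn filling: a survey}, in Knot theory
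(Warsaw, 1995), Banach Center Publ. {\bf 42} (1998), 129--144.

\noindent[Ma] V. Maillot, {\it G\'eom\'etrie d'Arakelov des vari\'et\'es
toriques et fibr\'es en droites int\'egrables}, M\'em. Soc. Math. Fr.
{\bf 80} (2000).

\noindent[Mi] P. Milley, {\it Minimum volume hyperbolic $3$-manifolds},
J. Topol. {\bf 2} (2009), 181--192.

\noindent[NeZ] W. Neumann and D. Zagier, {\it Volumes of hyperbolic
three-manifolds}, Topology {\bf 24} (1985), 307--332.

\noindent[NiZ] Y. Ni and X. Zhang, {\it Finite Dehn surgeries on knots in
$S^3$}, Algebr. Geom. Topol. {\bf 18} (2018), 441--492.

\noindent[Th] W. Thurston, {\it The geometry and topology of three-manifolds},
lecture notes, Princeton University, 1979.

\noindent[We] J. Weeks, {\it Hyperbolic structures on three-manifolds},
Ph.D. thesis, Princeton University, 1985.
}

\end{document}
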